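\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\id}{{\sf id}}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title[Fatou components of transcendental H\'enon maps]{The complex structure of Fatou components of transcendental H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Transcendental H\'enon maps are known to have oscillating wandering domains biholomorphic to $\C^2$ and to a Short $\C^2$. We give the complete list: a complex manifold is biholomorphic to a Fatou component of a transcendental H\'enon map if and only if it is biholomorphic to a Runge domain in $\C^2$. Every such manifold occurs both as an oscillating and as an escaping wandering domain, with any Jacobian that the volume allows.
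\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{ABP} Arosio, Boc Thaler and Peters showed that a Short $\C^2$, in the sense of Forn{\ae}ss \cite{F}, can be an oscillating wandering Fatou component of a transcendental H\'enon map. Such a map is an automorphism
$$
F(z,w)=(f(z)-\delta w,z),
$$
where $f$ is a transcendental entire function and $\delta\neq0$ is the Jacobian determinant. In this paper we find all complex manifolds that occur in this way, and we show that other kinds of Fatou components add nothing to the list.

As in \cite{ABFP}, the Fatou set is the largest open set on which the iterates form a normal family of maps into $\PP^2$. A Fatou component $V$ is \emph{wandering} if the sets $F^n(V)$ are pairwise disjoint. It is \emph{escaping} if $F^n\to\infty$ on $V$, and \emph{oscillating} if one subsequence of $(F^n)$ tends to infinity on $V$ while another is locally bounded. By a \emph{Runge domain} we mean a connected open set that contains the polynomial hull of each of its compact subsets. Equivalently, it is a pseudoconvex domain on which the polynomials are dense in the holomorphic functions.

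Oscillating wandering domains of automorphisms of $\C^2$ go back to Forn{\ae}ss and Sibony \cite{FS}. For transcendental H\'enon maps, Arosio, Benini, Forn{\ae}ss and Peters \cite{ABFP} obtained escaping and oscillating wandering domains biholomorphic to $\C^2$, and an invariant component biholomorphic to the product of a half-plane and $\C$. An invariant component biholomorphic to the bidisk was found in \cite{BSZ}. In the much larger class of all automorphisms of $\C^m$, Boc Thaler \cite{BT} realized bounded regular domains with polynomially convex closure as escaping and as oscillating wandering domains. In the opposite direction, Fatou components of transcendental H\'enon maps are pseudoconvex \cite{ABFP2}. Our main result is the following.

\begin{theorem}\label{thm:main}
For a complex manifold $\mathcal M$ the following are equivalent.
\begin{enumerate}
\item $\mathcal M$ is biholomorphic to a Runge domain in $\C^2$.
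\item For every $\delta$ with $0<|\delta|<1$, $\mathcal M$ is biholomorphic to an oscillating wandering domain of a transcendental H\'enon map with Jacobian $\delta$.
\item For every $\delta\neq 0$, $\mathcal M$ is biholomorphic to an escaping wandering domain of a transcendental H\'enon map with Jacobian $\delta$.
\item $\mathcal M$ is biholomorphic to a Fatou component of a transcendental H\'enon map.
\end{enumerate}
\end{theorem}

\begin{remark}
The range of $\delta$ in (2) is optimal. If $|\delta|\geq1$, the iterates of a ball in a wandering domain are pairwise disjoint and have non-decreasing volume, so a bounded set cannot contain infinitely many of them.

The domains of \cite{ABP} are increasing unions of images of a ball under automorphisms of $\C^2$. They are therefore Runge, and the theorem of \cite{ABP} is a special case of (1)$\Rightarrow$(2). The ball, the bidisk and $\C^*\times\C$ also occur as oscillating wandering domains; the last of these has a Runge embedding by \cite{BRS}. On the other hand, $\C^*\times\C^*$ and the product of two annuli never occur as Fatou components, since $H^2(\Omega,\C)=0$ for every Runge domain $\Omega\subset\C^2$ \cite[Section 2.7]{H}.
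\end{remark}

Most Fatou components are Runge as they stand. The next result is an analogue of Baker's theorem \cite{Ba2} on multiply connected Fatou components of entire functions. We write $z_n$ for the first coordinate of $F^n$.

\begin{theorem}\label{thm:runge}
Let $V$ be a Fatou component of a transcendental H\'enon map $F$. If $V$ is not a Runge domain, then $V$ is wandering, $F^n\to[1:0:0]$ on $V$, and for every compact $K\subset V$
\begin{equation}\label{eq:fast}
\frac{\min_K\log|z_{n+1}|}{\max_K\log|z_n|}\longrightarrow\infty .
\end{equation}
In particular, periodic and oscillating Fatou components are Runge.
\end{theorem}

Non-Runge components do exist, as we show in the appendix. To prove (4)$\Rightarrow$(1) we construct a different, Runge, embedding for each of them.

Theorem \ref{thm:main} concerns biholomorphism types, and we do not characterize the subsets of $\C^2$ that are Fatou components. Our construction does show that, in dimension two, the domains of \cite{BT} can be realized exactly by H\'enon maps.

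\begin{theorem}\label{thm:exact}
Let $\Omega\subset\C^2$ be a bounded domain such that $\ov\Omega$ is polynomially convex and $\Omega=\inter\ov\Omega$. Then $\Omega$ is an oscillating wandering domain of a transcendental H\'enon map with any prescribed Jacobian $0<|\delta|<1$. It is also an escaping wandering domain of such a map with any prescribed Jacobian $\delta\ne0$.
\end{theorem}

Our construction takes two ideas from \cite{ABFP,ABP}: orbits return by passing near a saddle point, and Runge approximation lets a single map imitate a finite composition of H\'enon maps. The plurisubharmonic method of those papers is replaced by finite sets of points that are separated from the wandering orbit, in the spirit of \cite{BT}. In \cite{BT} these points are placed around a domain known in advance. Here the position of the Fatou component is not known in advance, so we place them around the sets of an exhaustion of the model domain, and use the constant Jacobian to pull them back to the boundary of the component.

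\section{Preparatory results}

We use the maximum norm on $\C^2$, and write $B(p,r)$ for its open balls and $D(a,r)$ for disks in $\C$. We identify $(z,w)$ with $[z:w:1]$ and give $\PP^2$ the Fubini--Study distance. The number $\delta\neq0$ is fixed, and for a holomorphic function $g$ we put
$$H_g(z,w):=(g(z)-\delta w,z).$$
If $F=H_f$, then $F^n=(z_n,z_{n-1})$ for all $n\in\mathbb Z$, and
\begin{equation}\label{eq:rec}
z_{n+1}+\delta z_{n-1}=f(z_n).
\end{equation}
Let $M(r):=\max_{|z|\le r}|f(z)|$. If $f$ is transcendental, then $\log M(r)/\log r\to\infty$, and hence $M(2r)/M(r)\to\infty$ by the three circles theorem.

We will use the following standard facts about the polynomial hull $\wh K$ of a compact set $K$; see \cite{H,St}. By the Oka--Weil theorem,
\begin{equation}\label{eq:OW}
\max_{\wh K}|u|=\max_K|u|\qquad\text{for $u$ holomorphic near $\wh K$.}
\end{equation}
If $K$ is connected, then so is $\wh K$. If $L$ contains the $\epsilon$-neighborhood of $K$, then $\wh L$ contains the $\epsilon$-neighborhood of $\wh K$, as one sees by translating $K$. A polynomially convex set has a basis of polynomially convex compact neighborhoods, and it stays polynomially convex when finitely many points are added.

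We also use the stability of injective maps. If $E$ is holomorphic and injective on an open set $N\subset\C^2$, and $K\subset N$ and $Q\subset E(N)$ are compact, then every holomorphic map close enough to $E$ on $N$ is injective on $K$ and has $Q$ in its image.

We need two results from Anders\'en--Lempert theory. The first is \cite[Proposition 2.1]{Fo}, see also \cite[Proposition 3.1]{FK}. The second is \cite[Theorem 2.1]{FR}.

\begin{theorem}\label{thm:move}
Let $K\subset\C^2$ be compact and polynomially convex, let $p,q\notin K$, and let $\epsilon>0$. There is a polynomial automorphism $\Psi$ with Jacobian $1$ such that $\Psi(p)=q$ and $\|\Psi-\id\|<\epsilon$ on $K$.
\end{theorem}

\begin{theorem}\label{thm:AL}
Let $E^s$, $0\le s\le1$, be a smooth path of injective holomorphic maps from a neighborhood of a compact set $P\subset\C^2$ into $\C^2$. If $E^s(P)$ is polynomially convex for every $s$, then $E^1$ is a uniform limit on $P$ of maps $\Psi\circ E^0$ with $\Psi\in\Aut(\C^2)$.
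\end{theorem}

\begin{lemma}\label{lem:cover}
Let $u$ be holomorphic near $\wh K$. If $|u|\geq r$ on $K$ and $|u|<r$ at some point of $\wh K$, then $u(\wh K)\supset D(0,r)$.
\end{lemma}

\begin{proof}
Suppose that $u$ omits $a\in D(0,r)$ on $\wh K$. The function $(r^2-\bar au)/(r(u-a))$ is holomorphic near $\wh K$. Its modulus is at most $1$ on $K$, and larger than $1$ where $|u|<r$. This contradicts \eqref{eq:OW}.
\end{proof}

\begin{lemma}\label{lem:harnack}
Let $K$ be a compact subset of a Fatou component of an automorphism $F$ of $\C^2$. There is $C\geq 1$ such that
$$
\log(e+\|F^n(p)\|)\leq C\log(e+\|F^n(q)\|),\qquad\forall\,p,q\in K,\ n\geq0 .
$$
\end{lemma}

\begin{proof}
The open sets
$$\{|z|,|w|<4|t|\},\qquad \{|z|>3|t|,\ 2|z|>|w|\},\qquad \{|w|>3|t|,\ 2|w|>|z|\}$$
cover $\PP^2=\{[z:w:t]\}$. By equicontinuity, every point of the component has a ball $B$ around it such that each $F^n(B)$ lies in one of them. Thus either $\|F^n\|<4$ on $B$, or one coordinate $u$ of $F^n$ satisfies $|u|>3$ and $2|u|>\|F^n\|$ on $B$. In the second case $\log|u|$ is positive, harmonic, and comparable to $\log(e+\|F^n\|)$. Harnack's inequality gives the estimate on a smaller ball, and finitely many such balls cover a connected set containing $K$.
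\end{proof}

\section{Realization of Runge domains}

Let $\mathcal N$ be the set of polynomials $f$ with $f(0)=0$ and $f'(0)=3$. We say that a compact subset of $\C^2$ \emph{lies beyond} $R$ if its projection to the $z$-axis is contained in an open disk whose closure is disjoint from $\ov D(0,R+1)$. Our constructions repeat the following step, which will be proved in Section \ref{sec:step}.

\begin{proposition}\label{prop:step}
Let $f_0\in\mathcal N$, $R\geq1$ and $\eta>0$. Let $S\subset\C^2$ be compact and polynomially convex, let $Y\subset\C^2\setminus S$ be finite, and assume that $S\cup Y$ lies beyond $R$. Let $S'\supset S$ be compact.

Then there exist $\tilde f\in\mathcal N$ with $|\tilde f-f_0|<\eta$ on $\ov D(0,R)$, numbers $\tilde R>R+1$ and $\epsilon>0$, integers $0<s<\tau$, and a polynomial automorphism $G$ with Jacobian $\delta^\tau$, with the following properties. The set $G(S')$ lies beyond $\tilde R$, and for every entire $f$ with $|f-\tilde f|\leq\epsilon$ on $\ov D(0,\tilde R)$ the map $F=H_f$ satisfies:
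\begin{enumerate}
\item[(a)] $\|G^{-1}\circ F^\tau-\id\|<\eta$ on $S$;
\item[(b)] $F^n(S)$ has diameter less than $\eta$ in $\PP^2$ for $1\leq n\leq\tau$;
\item[(c)] $F^s(S)$ and $F^s(Y)$ lie in the $\eta$-neighborhoods of $[1:0:0]$ and $[0:1:0]$ respectively;
\item[(d)] on $S$ we have $\|F^n\|<\tilde R$ for $0\le n<\tau$, and $\|F^\tau\|>e^{\tilde R}$;
\item[(e)] on $S$ we have $\|F^n\|>R$ for $0\leq n\leq\tau$.
\end{enumerate}
If $|\delta|<1$, the same holds with \textup{(e)} replaced by
\begin{enumerate}
\item[(e$'$)] $F^n(S)\subset B(0,1)$ for some $0<n<\tau$.
\end{enumerate}
\end{proposition}

We start with $f_1(z)=3z$, $R_1=1$ and $N_1=0$. At step $j$ we will choose $S_j,Y_j,S_j'$ and $\eta_j$, and apply the proposition to $f_j$ and $R_j$. We denote the output by $f_{j+1},R_{j+1},\epsilon_j,s_j,\tau_j,G_j$, and put $N_{j+1}:=N_j+\tau_j$. We use (e) at every step in the escaping case, and (e$'$) at every step in the oscillating case. We always require
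$$\eta_1<1,\qquad \eta_{j+1}\leq\tfrac12\min\{\eta_j,\epsilon_j\}.$$
Then $(f_j)$ converges to an entire function $f$ with $|f-f_j|\leq2\eta_j$ on $\ov D(0,R_j)$. In particular $|f-f_{j+1}|\leq\epsilon_j$ on $\ov D(0,R_{j+1})$, so $F:=H_f$ satisfies the conclusions of every step.

\begin{lemma}\label{lem:wander}
Let $U$ be a domain such that for every compact $K\subset U$ we have $F^{N_j}(K)\subset S_j$ for all large $j$. Then $f$ is transcendental, and $U$ is contained in a wandering Fatou component $V$. This component is escaping if \textup{(e)} was used, and oscillating if \textup{(e$'$)} was used.
\end{lemma}

\begin{proof}
By (b) the diameter of $F^n(K)$ in $\PP^2$ tends to $0$. Hence $U$ lies in a Fatou component $V$, and all limit functions on $V$ are constant. Fix $p\in U$ and $k\geq1$. By (d), for large $j$ we have
$$
\|F^{N_j-k}(p)\|<R_j,\qquad \|F^{N_j}(p)\|>e^{R_j}.
$$
For $k=1$ this gives $M(R_j)\geq e^{R_j}-|\delta|R_j$, so $f$ is transcendental. If $F^k(V)=V$, then the two inequalities contradict Lemma \ref{lem:harnack} for the set $\{p,F^k(p)\}$. Thus $V$ is wandering. The last statement follows from (d) and (e) or (e$'$), since the limit functions are constant.
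\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, \textup{(1)}$\Rightarrow$\textup{(2)} and \textup{(1)}$\Rightarrow$\textup{(3)}]
Let $\Omega$ be a Runge domain. Exhaust it by connected polynomially convex compact sets $K_0,K_1,\dots$ with $K_j\subset\inter K_{j+1}$, and let $K_j^+$ be the closed $1$-neighborhood of $K_j$. Put $r_j:=\operatorname{dist}(K_j,\C^2\setminus K_{j+1})$, and choose $\gamma_j>0$ with
\begin{equation}\label{eq:gamma}
\sum_{i\geq j}\gamma_i<\min\{r_{j-1},r_j\},\qquad\forall\, j\geq1.
\end{equation}

Along with the induction we construct polynomial automorphisms $\Theta_j$ with Jacobian $\delta^{N_j}$ such that $\Theta_j(K_j^+)$ lies beyond $R_j$. For $\Theta_1$ we take a translation. Given $\Theta_j$, choose $\kappa_j\geq1$ such that
\begin{equation}\label{eq:kappa}
\|\Theta_j^{-1}(x)\|\leq\kappa_j\qquad\text{whenever}\quad\|x\|\leq\big(e+\max_{K_j}\|\Theta_j\|\big)^j .
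\end{equation}
Choose a finite set $\Xi_j\subset K_j^+\setminus K_j$ such that every point of $\partial K_j$ is within distance $1/(j\kappa_j)$ of $\Xi_j$. Apply the proposition with
$$
S_j:=\Theta_j(K_j),\qquad Y_j:=\Theta_j(\Xi_j),\qquad S_j':=\Theta_j(K_{j+1}^+),
$$
and put $\Theta_{j+1}:=G_j\circ\Theta_j$. Since $\Theta_j^{-1}$ is uniformly continuous near $S_j$, we can take $\eta_j$ so small that (a) implies
\begin{equation}\label{eq:close}
\|\Theta_{j+1}^{-1}\circ F^{\tau_j}\circ\Theta_j-\id\|<\gamma_j\quad\text{on }K_j .
\end{equation}

For the limit map $F$ define
$$
\psi_j:=\Theta_j^{-1}\circ F^{N_j},\qquad U_j:=\psi_j^{-1}(K_j),\qquad U:=\bigcup_{j\geq1}U_j .
$$
Each $\psi_j$ is an automorphism with Jacobian $1$, and \eqref{eq:close} says that $\|\psi_{j+1}-\psi_j\|<\gamma_j$ on $U_j$.

\medskip
Claim 1: {\it $U$ is a domain biholomorphic to $\Omega$.}

This is the usual push-out argument, compare \cite{DE}. Since $\gamma_j<r_j$ we have $U_j\subset\inter U_{j+1}$. So $U$ is a domain, and $(\psi_j)$ converges locally uniformly on $U$ to a map $\psi$, with $\|\psi-\psi_j\|\leq\sum_{i\geq j}\gamma_i$ on $U_j$. The limit has Jacobian $1$, hence it is injective by Hurwitz's theorem. By \eqref{eq:gamma} we have $\psi(U_j)\subset K_{j+1}\subset\Omega$. If $y\in K_{j-1}$, then $x\mapsto y+x-\psi(\psi_j^{-1}(x))$ maps the ball $\ov B(y,\sum_{i\geq j}\gamma_i)\subset K_j$ into itself. It has a fixed point, so $y\in\psi(U_j)$. Thus $\psi(U)=\Omega$.

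\medskip
Since $F^{N_j}(U_j)=S_j$, Lemma \ref{lem:wander} shows that $f$ is transcendental and that $U$ lies in a wandering Fatou component $V$ of the required type.

\medskip
Claim 2: {\it $U=V$.}

Otherwise there is a point $p\in V\cap\partial U$. Choose $r>0$ with $\ov B(p,3r)\subset V$, and a point $p_0\in U\cap B(p,r)$. For large $j$ we have $\psi_j(p_0)\in K_j$ and $\psi_j(p)\notin K_j$. So there is $y_j\in B(p,r)$ with $\psi_j(y_j)\in\partial K_j$.

As $F^{N_j}(p_0)\in\Theta_j(K_j)$, Lemma \ref{lem:harnack} and \eqref{eq:kappa} give $\|\psi_j\|\leq\kappa_j$ on $B(p,3r)$ for large $j$. By Cauchy's estimates the entries of $d\psi_j$ are bounded by $\kappa_j/r$ on $B(p,2r)$. A $2\times2$ matrix of determinant $1$ has the same entries as its inverse, up to order and sign. Therefore
$$
\|(d\psi_j)^{-1}\|\leq 2\kappa_j/r\quad\text{on }B(p,2r).
$$
Join $\psi_j(y_j)$ to a point of $\Xi_j$ by a segment of length at most $1/(j\kappa_j)$. Its preimage under $\psi_j$ starts at $y_j$, and has length at most $2/(jr)$ as long as it stays in $B(p,2r)$. For large $j$ it therefore does not leave this ball, and it ends at a point $x_j$ with $\|x_j-y_j\|\leq2/(jr)$.

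Now $F^{N_j}(y_j)\in S_j$ and $F^{N_j}(x_j)\in Y_j$. By (c),
$$
F^{N_j+s_j}(y_j)\to[1:0:0],\qquad F^{N_j+s_j}(x_j)\to[0:1:0].
$$
This contradicts the equicontinuity of the iterates on $\ov B(p,2r)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
Conjugation by $(z,w)\mapsto(z+c,w+c)$ preserves the class of transcendental H\'enon maps with Jacobian $\delta$, so we may assume that $\ov\Omega$ lies beyond $1$. Choose polynomially convex compact sets $L_i$ with $L_{i+1}\subset\inter L_i$ and $\bigcap_i L_i=\ov\Omega$, such that $L_1$ lies beyond $1$. Write $F_j:=H_{f_j}$. Our induction hypothesis, which holds for $j=1$, is:
\begin{itemize}
\item[$(*)$] for $0\leq n<N_j$ the first coordinate of $F_j^n$ maps $L_{2j-1}$ into $D(0,R_j)$, and $F_j^{N_j}(L_{2j-1})$ lies beyond $R_j$.
\end{itemize}
Choose a finite set $\Xi_j\subset\inter L_{2j-1}\setminus L_{2j}$ such that every point of $\partial L_{2j}$ is within distance $1/j$ of $\Xi_j$. Put $S_j:=F_j^{N_j}(L_{2j})$ and $Y_j:=F_j^{N_j}(\Xi_j)$, and let $S_j'$ be the closed $1$-neighborhood of $S_j$. By $(*)$ we can take $\eta_j$ so small that every entire $g$ with $|g-f_j|\leq2\eta_j$ on $\ov D(0,R_j)$ has the following properties:
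\begin{enumerate}
\item[(i)] for $0\le n<N_j$ the first coordinate of $H_g^n$ maps $L_{2j-1}$ into $D(0,R_j)$;
\item[(ii)] $H_g^{N_j}(L_{2j+1})\subset S_j$;
\item[(iii)] every point of $\Xi_j$ is within distance $1/j$ of $H_g^{-N_j}(Y_j)$.
\end{enumerate}
For $g=f_{j+1}$, properties (i), (ii), (a) and (d) give $(*)$ for $j+1$.

For $g=f$, property (ii) gives $F^{N_j}(\ov\Omega)\subset S_j$ for all $j$. So Lemma \ref{lem:wander} applies to $U=\Omega$. Let $p\in\partial\Omega$. Since $\Omega=\inter\ov\Omega$, the point $p$ is a limit of points outside $\ov\Omega$, and hence its distance to $\partial L_{2j}$ tends to $0$. By (iii) there are points $x_j\to p$ with $F^{N_j}(x_j)\in Y_j$, while $F^{N_j}(p)\in S_j$. By (c) the iterates are not equicontinuous at $p$. Thus $\Omega$ is the whole Fatou component.
\end{proof}

\section{Proof of Proposition \ref{prop:step}}\label{sec:step}

Put $\lambda:=-\delta$, so that $H_0^2=\lambda\cdot\id$.

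\begin{lemma}\label{lem:word}
Let $\Psi$ be a polynomial automorphism with Jacobian $1$. For some $m_0\geq1$ the map $\lambda^{m_0}\Psi$ is a composition of $2m_0$ maps $H_g$ with $g$ polynomial.
\end{lemma}

\begin{proof}
By Jung's theorem \cite{J}, $\Psi$ is a composition of some number $m_0\geq 1$ of polynomial shears of the forms $(z+g(w),w)$ and $(z,w+g(z))$. Conjugation by a dilation preserves these forms. Hence $\lambda^{m_0}\Psi$ is a composition of $m_0$ maps, each equal to $\lambda$ times a shear. It remains to note that
$$
H_g\circ H_0(z,w)=(\lambda z+g(\lambda w),\lambda w),\qquad H_0\circ H_g(z,w)=(\lambda z,\lambda w+g(z)).\qedhere
$$
\end{proof}

The next lemma is a variant of \cite[Lemma 7.5]{ABFP}.

\begin{lemma}\label{lem:passage}
Let $|\delta|<1$, $f_0\in\mathcal N$ and $R\geq1$. There are distinct numbers $\zeta_0,\dots,\zeta_\ell$ such that
\begin{enumerate}
\item[(i)] $H_{f_0}(\zeta_i,\zeta_{i-1})=(\zeta_{i+1},\zeta_i)$ and $|\zeta_i|<R$ for $0<i<\ell$;
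\item[(ii)] $R<|\zeta_0|<R+1$ and $R<|\zeta_\ell|<R+1$;
\item[(iii)] $(\zeta_i,\zeta_{i-1})\in B(0,1)$ for some $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $H_{f_0}^n=(z_n,z_{n-1})$. The multipliers at the origin are the roots of $t^2-3t+\delta$, so the origin is a saddle. If $\mu$ is the expanding multiplier, then $dz_n$ takes the value $\mu^{n+1}$ on the unstable eigenvector $(\mu,1)$. In particular the functions $z_n$ are non-constant and pairwise distinct.

Let $W$ be a connected local unstable manifold whose backward iterates stay in $B(0,1)$. The functions $z_n$, $n\geq0$, are not uniformly bounded on $W$. Since $W$ is connected and contains the origin, there are $b>0$ and $q_0\in W$ such that
\begin{equation}\label{eq:fw}
R<\max_{0\leq n\leq b}|z_n|<R+1
\end{equation}
at $q_0$. This inequality then holds on a ball $B\subset B(0,1)$ around $q_0$. The backward iterates expand volume, so they are not uniformly bounded on $B$, whereas the backward orbit of $q_0$ stays in $B(0,1)$. Hence for some $a<0$ the inequality
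\begin{equation}\label{eq:bw}
R<\max_{a\leq n\leq 0}|z_n|<R+1
\end{equation}
holds on a non-empty open subset of $B$. Choose $q$ in this subset such that the numbers $z_n(q)$, $a\leq n\leq b$, are distinct and none has modulus $R$. By \eqref{eq:fw} and \eqref{eq:bw} we can cut this sequence at the largest negative and the smallest positive index with $|z_n(q)|>R$. Renumbering gives the lemma.
\end{proof}

We now prove the proposition. We first construct a function $h$, holomorphic near a finite union of disjoint closed disks, such that $H_h$ has the required behavior.

Choose $\rho$ with $S\subset\{|z|<\rho\}$. We apply Theorem \ref{thm:move} to the points of $Y$ one at a time, keeping the images of $S$ and of the other points almost fixed. This gives a polynomial automorphism $\Psi$ with Jacobian $1$ such that
$$\Psi(S)\subset\{|z|<\rho\},\qquad \Psi(Y)\subset\{|z|>\rho\}.$$
By Lemma \ref{lem:word} we can write $\lambda^{m_0}\Psi=H_{g_{k-1}}\circ\dots\circ H_{g_0}$ with $k=2m_0$. Let $m\geq m_0+2$ be an integer to be chosen, put $N:=2m$, and set $g_n:=0$ for $k\leq n<N$. Define polynomials $u_n(z,w)$ by
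$$u_{-1}=w,\qquad u_0=z,\qquad u_{n+1}=g_n(u_n)-\delta u_{n-1}.$$
Then $(u_k,u_{k-1})=\lambda^{m_0}\Psi$ and $(u_N,u_{N-1})=\lambda^m\Psi$. Given constants $c_1,\dots,c_N$, and with $c_{-1}=c_0=0$, put
$$
v_n:=u_n+c_n,\qquad h_n(t):=g_n(t-c_n)+c_{n+1}+\delta c_{n-1}.
$$
Then $H_{h_n}(v_n,v_{n-1})=(v_{n+1},v_n)$ for $0\leq n<N$.

Let $\Delta_0$ be a closed disk, disjoint from $\ov D(0,R+1)$, whose interior contains the projection of $S\cup Y$. For $1\leq n<N$ let $\Delta_n:=\ov D(c_n,\rho_n)$. The radii do not depend on the constants $c_i$, and are chosen so that
\begin{itemize}
\item $u_n(S)\subset D(0,\rho_n)$ for all $n$;
\item $u_n(Y)\subset D(0,\rho_n)$ for $n<k$;
\item $\rho_k=|\lambda|^{m_0}\rho$, so that $v_k(Y)$ is disjoint from $\Delta_k$.
\end{itemize}
Let $\Delta^*$ be a union of pairwise disjoint closed disks of radius at most $1$, centered at the points of $v_k(Y)$ and disjoint from $\Delta_k$. We will choose the $c_i$ so that the following definition makes sense:
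$$
h:=f_0\ \text{ near }\ov D(0,R),\qquad h:=h_n\ \text{ near }\Delta_n,\qquad h:=0\ \text{ near }\Delta^*.
$$
Then $H_h^n=(v_n,v_{n-1})$ on $S$ for $n\leq N$, and on $Y$ for $n\leq k$. With $s:=k+1$ we get
\begin{equation}\label{eq:split}
H_h^s=(v_{k+1},v_k)\ \text{ on }S,\qquad H_h^s=(-\delta v_{k-1},v_k)\ \text{ on }Y.
\end{equation}

\medskip
{\it The case} (e). Let $m:=m_0+2$ and $\tau:=N$. Choose $c_1,\dots,c_{N-1}$ in turn, each of sufficiently large modulus compared with everything chosen before. Then the sets $\ov D(0,R+1),\Delta_0,\dots,\Delta_{N-1},\Delta^*$ are pairwise disjoint, and $(v_n,v_{n-1})(S)$ is as close to $[1:0:0]$ as we wish for $1\le n<N$. By \eqref{eq:split}, $H_h^s(Y)$ is as close to $[0:1:0]$ as we wish.

Choose $\tilde R$ such that $D(0,\tilde R)$ contains all these disks and $S\subset B(0,\tilde R)$. Finally put $G:=(v_N,v_{N-1})$, and choose $|c_N|$ so large that $G(S')$ lies beyond $\tilde R$, that $\|G\|>e^{\tilde R}$ on $S$, and that $G(S)$ is close to $[1:0:0]$. This last choice does not move any disk. Now (a)--(e) hold for $H_h$.

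\medskip
{\it The case} (e$'$). Take $\zeta_0,\dots,\zeta_\ell$ from Lemma \ref{lem:passage}, and put $c_{N-1}:=\zeta_0$ and $c_N:=\zeta_1$. Thus
$$
(v_N,v_{N-1})=(\zeta_1,\zeta_0)+\lambda^m\Psi .
$$
Let $\Delta_{N-1}$ and $\Delta'$ be disjoint closed disks in $\{R<|z|<R+1\}$, centered at $\zeta_0$ and $\zeta_\ell$. Since $|\lambda|<1$, we can choose $m$ so large that $v_{N-1}(S)\subset\inter\Delta_{N-1}$, and that the sets
$$
T_i:=H_{f_0}^{\,i-1}\circ(v_N,v_{N-1})(S),\qquad 1\leq i\leq\ell,
$$
are as close as we wish to the points $(\zeta_i,\zeta_{i-1})$. In particular we may assume that each $T_i$ has diameter less than $\eta$ in $\PP^2$, that some $T_i$ lies in $B(0,1)$, and that the projection of $T_i$ lies in $D(0,R)$ for $i<\ell$ and in $\inter\Delta'$ for $i=\ell$.

Next choose $c_1,\dots,c_{N-2}$ and $\tilde R$ as in the previous case. Since $s\leq N-2$, we again obtain (c). The set $(v_{N-1},v_{N-2})(S)$ is close to $[0:1:0]$, so it also has small diameter in $\PP^2$. Extend $h$ by a constant $c$ near $\Delta'$, and put
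$$
\tau:=N+\ell,\qquad G:=H_c\circ H_{f_0}^{\,\ell-1}\circ(v_N,v_{N-1}).
$$
Then $H_h^\tau=G$ on $S$. For $|c|$ large enough, $G(S')$ lies beyond $\tilde R$, and (a)--(d) and (e$'$) hold for $H_h$.

\medskip
In both cases $G$ is a polynomial automorphism with Jacobian $\delta^\tau$. Let $E\subset D(0,\tilde R)$ be the union of the disjoint closed disks near which $h$ was defined. The conditions that we verified are open, and they only involve finitely many iterates of compact sets, along which $h$ is evaluated in the interior of $E$. Hence there is $0<\epsilon<\eta$ such that they hold for every entire $f$ with $|f-h|\leq2\epsilon$ on $E$. By Runge's theorem, followed by a small affine correction, there is $\tilde f\in\mathcal N$ with $|\tilde f-h|<\epsilon$ on $E$. This proves Proposition \ref{prop:step}.\qed

\section{Proof of Theorem \ref{thm:runge}}\label{sec:runge}

Assume that $V$ is not Runge. Then there is a connected compact set $K_0\subset V$ with $\wh{K_0}\not\subset V$. Choose connected compact sets $K,L\subset V$ with $K_0\subset\inter K$ and $K\subset\inter L$. Since $\wh{K_0}$ is connected and contained in $\inter\wh K$, the iterates of $F$ are not normal on $\inter\wh K$.

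Let $C$ be the constant of Lemma \ref{lem:harnack} for $L$, and put
$$
\Lambda_n:=\log\big(e+\max_L\|F^n\|\big),\qquad r_n:=e^{\Lambda_n/(2C)} .
$$
Then
\begin{equation}\label{eq:size}
\|F^n\|\leq e^{\Lambda_n}\ \text{ on }\wh L,\qquad \|F^n\|\geq r_n^2-e\ \text{ on }L .
\end{equation}
Call $n$ a \emph{forward time} if $z_n(\wh L)\supset D(0,r_n)$, and a \emph{backward time} if $z_{n-1}(\wh L)\supset D(0,r_n)$.

\medskip
Claim 1: {\it There is $\Lambda$ such that the following holds whenever $\Lambda_n\geq\Lambda$. If $n$ is a forward time, then so is $n+1$, and
\begin{equation}\label{eq:grow}
\Lambda_{n+1}\geq\tfrac12\log M(r_n)\geq4C\Lambda_n .
\end{equation}
If $n\geq1$ is a backward time, then so is $n-1$, and $\Lambda_{n-1}\geq4C\Lambda_n$.}

Let $n$ be a forward time. By \eqref{eq:rec} and \eqref{eq:size},
$$\max_L|z_{n+1}|=\max_{\wh L}|z_{n+1}|\geq M(r_n)-|\delta|e^{\Lambda_n}.$$
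As $f$ is transcendental, this gives \eqref{eq:grow} when $\Lambda_n$ is large. Thus $r_{n+1}\geq e^{2\Lambda_n}$. On $L$ we have $\|F^{n+1}\|\geq r_{n+1}^2-e\geq r_{n+1}>|z_n|$, and therefore $|z_{n+1}|\geq r_{n+1}$. At a zero of $z_n$ in $\wh L$, on the other hand,
$$|z_{n+1}|\leq|f(0)|+|\delta|e^{\Lambda_n}<r_{n+1}.$$
By Lemma \ref{lem:cover}, $n+1$ is a forward time. The proof for backward times is the same, using $z_{n-2}=(f(z_{n-1})-z_n)/\delta$.

It follows, by going back to time $0$, that no $n$ with $\Lambda_n>\max\{\Lambda,\Lambda_0\}$ is a backward time.

\medskip
Claim 2: {\it There is a forward time $n$ with $\Lambda_n\geq\Lambda$.}

Take a sequence of iterates that has no subsequence converging locally uniformly on $\inter\wh K$. We may assume that it converges on $V$. In the proof of this claim $n$ runs through this sequence. The sequence is unbounded on $K$, as otherwise it would be bounded on $\wh K$. By Hurwitz's theorem the limit therefore takes all its values in the line at infinity. Hence $\Lambda_n\to\infty$, and $z_n/z_{n-1}$ converges to a holomorphic map $\phi\colon V\to\PP^1$.

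Suppose first that $\phi$ has no zero on $K$. Then $|z_n|\geq c\|F^n\|$ on $K$, for some $c>0$ and all large $n$. If $z_n$ had no zero on $\wh K$ for infinitely many $n$, then by \eqref{eq:OW} the functions $1/z_n$ and $z_{n-1}/z_n$ would be uniformly bounded on $\wh K$ for these $n$. A subsequence of $F^n=[1:z_{n-1}/z_n:1/z_n]$ would then converge on $\inter\wh K$, which is excluded. So $z_n$ has a zero on $\wh K$ for large $n$. By \eqref{eq:size} we have $|z_n|\geq r_n$ on $K$, and Lemma \ref{lem:cover} shows that $n$ is a forward time.

Suppose next that $\phi\not\equiv0$, but that $\phi$ vanishes at a point of $K$. Take a small closed affine disk in $L$, centered at this point, such that $\phi$ is finite on the disk and has no zero on its boundary. On the boundary we have $|z_n|\geq c\|F^n\|\geq r_n$ for large $n$, and by Hurwitz's theorem $z_n$ has a zero in the disk. Again $n$ is a forward time.

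Finally, if $\phi\equiv0$, then the first argument, with $z_n$ and $z_{n-1}$ interchanged, shows that $n$ is a backward time for all large $n$ in the sequence. We have seen that this is impossible, and the claim is proved.

\medskip
By the two claims every large $n$ is a forward time. By \eqref{eq:grow} we get $\Lambda_n\to\infty$ and then $\Lambda_{n+1}/\Lambda_n\to\infty$. By Lemma \ref{lem:harnack}, on any compact subset of $V$ the function $\log(e+\|F^n\|)$ is comparable to $\Lambda_n$, uniformly in $n$. It follows that on such a set $\|F^{n+1}\|=|z_{n+1}|$ for large $n$, that \eqref{eq:fast} holds, and that $F^n\to[1:0:0]$. If $F^k(V)=V$ for some $k\geq1$, then Lemma \ref{lem:harnack} for $L\cup F^k(L)$ shows that $\Lambda_{n+k}/\Lambda_n$ is bounded, a contradiction. So $V$ is wandering.\qed

\section{Runge embeddings of the remaining components}

The implications (2)$\Rightarrow$(4) and (3)$\Rightarrow$(4) of Theorem \ref{thm:main} are trivial. To prove (4)$\Rightarrow$(1) it remains to consider a Fatou component $V$ that is not Runge. We first show that its iterates lie over large annuli on which $f$ has no zeros. Compare \cite{BeRS} for the corresponding picture in one variable.

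\begin{lemma}\label{lem:annuli}
Let $K\subset V$ be compact, and put
$$
A_n:=\Big\{\zeta\in\C:\min_K|z_n|\leq|\zeta|\leq\max_K|z_n|\Big\},\qquad\rho_n:=\max_K|z_{n-1}|.
$$
For all large $n$ we have $|f|>2|\delta|\rho_n$ on $A_n$, and $f$ has a zero in the bounded component of $\C\setminus A_n$.
\end{lemma}

\begin{proof}
We use Schottky's theorem in the following form. If $K'$ is a compact subset of a domain $W$, there is a constant $C'\ge1$ such that every holomorphic $u\colon W\to\C\setminus\{0,1\}$ with $\min_{K'}|u|\leq1$ satisfies $\max_{K'}|u|\leq C'$. Note that on any domain $W\Subset V$ the function $z_n$ has no zeros for large $n$.

Let $L$ be the connected compact set of Section \ref{sec:runge}, so that $z_n$ has a zero $q_n\in\wh L$ for all large $n$. Let $L_1\subset V$ be the closed $\epsilon$-neighborhood of $L$ for a small $\epsilon>0$. Let $W_1\Subset V$ be a domain containing $L_1$, and put $L_2:=\ov{W_1}$. We first show that
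\begin{equation}\label{eq:wide}
\max_{L_2}|z_n|\big/\min_{L_2}|z_n|\longrightarrow\infty .
\end{equation}

Put $a_n:=\max_{L_1}|z_n|$ and $b_n:=\max_{L_2}|z_n|$, and let $C_1$ be the Schottky constant of $L_1\subset W_1$. If $\zeta\notin z_n(\wh{L_2})$, then $|\zeta|\geq\min_{L_1}|z_n|$ by Lemma \ref{lem:cover}. Schottky's theorem for $z_n/\zeta$ then gives $|\zeta|\geq a_n/C_1$. Thus $z_n(\wh{L_2})\supset D(0,a_n/C_1)$, and by \eqref{eq:rec}
$$
b_{n+1}\geq M(a_n/C_1)-|\delta|b_{n-1}.
$$
The open $\epsilon$-neighborhood $W_0$ of $\wh L$ is connected and lies in $\wh{L_1}$. By the Schwarz lemma we have $|z_n|\leq a_n/(2C_1)$ on the ball $B(q_n,\epsilon/(2C_1))$. On this ball therefore
$$
|z_{n+1}|\leq M(a_n/(2C_1))+|\delta|b_{n-1}=o(b_{n+1}),
$$
where we used that $b_{n-1}=o(a_n)$ by \eqref{eq:fast}, and that $M(2r)/M(r)\to\infty$. The functions $z_{n+1}/b_{n+1}$ are bounded by $1$ on $W_0$, and each of their limit functions vanishes on some ball. So they tend to $0$ uniformly on $L$, which proves \eqref{eq:wide}.

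It suffices to prove the lemma when $K\supset L_2$. Let $W\Subset V$ be a domain containing $K$. If $z_n$ omits a value $\zeta\in A_n$ on $W$, then Schottky's theorem for $z_n/\zeta$ and $\zeta/z_n$ bounds $\max_K|z_n|/\min_K|z_n|$ by a constant independent of $n$. By \eqref{eq:wide} we conclude that $A_n\subset z_n(W)$ for large $n$. Hence on $A_n$
$$
|f|\geq\min_{\ov W}|z_{n+1}|-|\delta|\max_{\ov W}|z_{n-1}|.
$$
By \eqref{eq:fast} the right hand side exceeds both $2|\delta|\rho_n$ and $|f(0)|$ for large $n$. The minimum principle then gives the zero of $f$.
\end{proof}

Let $X:=\C^*\times\C$. We call a compact subset of $X$ \emph{$X$-convex} if it equals its hull with respect to $\mathcal O(X)$. For $t\in\C^*$ consider the automorphism
$$
\beta_t(z,w):=(z,w+t/z)
$$
of $X$. We denote the coordinates in its target by $(x,y)$.

\begin{lemma}\label{lem:crit}
Let $S\subset X$ be compact and $X$-convex, and let $E$ be an injective holomorphic map from an open neighborhood $N\subset X$ of $S$ into $\C^2$. If $\wh{E(S)}\subset E(N)$, then $E(S)$ is polynomially convex. In particular, $\beta_t(S)$ is polynomially convex when $|t|>\max_S|zw|$.
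\end{lemma}

\begin{proof}
For the first statement apply \eqref{eq:OW} to $u\circ E^{-1}$, for all $u\in\mathcal O(X)$. For the second, note that $|xy-t|<|t|$ on $\beta_t(S)$. The same then holds on its hull, which is therefore contained in $X=\beta_t(X)$.
\end{proof}

In the next two lemmas we write
$$A=\{r\leq|z|\leq R\},\qquad P=A\times\ov D(0,\rho),$$
where $0<r\leq R$ and $\rho\geq0$. The set $P$ is $X$-convex.

\begin{lemma}\label{lem:model}
Let $g$ be holomorphic near $\ov D(0,R)$, with a zero in $D(0,r)$ and with $|g|>2|\delta|\rho$ on $A$. Then $H_g(P)\subset X$. Let $E:=\beta_T\circ H_g$. If $\wh{E(P)}\subset X$, then $E(S)$ is polynomially convex for every $X$-convex compact set $S\subset P$. This is the case when $|T|>\max_P|z(g(z)-\delta w)|$.
\end{lemma}

\begin{proof}
The map $E$ is given by $x=g(z)-\delta w$ and $y=z+T/x$, and on $P$ we have $|\delta w|<|x|$. In particular $H_g(P)\subset X$. Assume that $Q:=\wh{E(P)}\subset X$. Then $z=y-T/x$ is a holomorphic function of $(x,y)$ near $Q$, and $|z|\leq R$ on $Q$ by \eqref{eq:OW}. Hence $w=(g(z)-x)/\delta$ is also holomorphic near $Q$. By \eqref{eq:OW} again, $|w|\leq\rho$ and $|\delta w/x|<1$ on $Q$.

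It follows that $g(z)=x+\delta w$ has no zero on $Q$, so that $z$ omits a value in $D(0,r)$ on $Q$. By Lemma \ref{lem:cover} we get $|z|\geq r$ on $Q$. Thus $Q=E(P)$, and Lemma \ref{lem:crit} applies to $S$. The last statement follows as before from $xy-T=z(g(z)-\delta w)$.
\end{proof}

The main point is that the two embeddings $\beta_t$ and $\beta_T\circ F$ of $P$ are approximately equivalent under automorphisms of $\C^2$, although $F$ may wind $P$ many times around the axis $\{z=0\}$.

\begin{lemma}\label{lem:key}
Let $\rho>0$. Suppose that $f$ has a zero in $D(0,r)$ and that $|f|>2|\delta|\rho$ on $A$. If $t$ and $T$ are large enough positive numbers, then $\beta_t$ is a uniform limit on $P$ of maps $\Psi\circ\beta_T\circ F$ with $\Psi\in\Aut(\C^2)$.
\end{lemma}

\begin{proof}
Let $\Gamma:=A\times\{0\}$. Call a map \emph{admissible} if it is holomorphic and injective near $\Gamma$, and sends $\Gamma$ to a polynomially convex set. We first join $\beta_T\circ F$ to $\beta_t$ by a path of admissible maps.

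Near $\ov D(0,R)$ write $f(z)=e^{g(z)}\prod_{i=1}^k(z-a_i)$, where $k\geq1$ and $|a_i|<r$. Put
$$
f_s(z):=e^{sg(z)}\prod_{i=1}^k(z-sa_i),\qquad0\leq s\leq1 .
$$
If $T>\max_s\max_A|zf_s(z)|$, then each $\beta_T\circ H_{f_s}$ is admissible, by Lemma \ref{lem:model} with $\rho=0$. This joins $\beta_T\circ F$ to $\beta_T\circ H_{f_0}$, where $f_0(z)=z^k$.

For any $\theta\neq0$ the map $\beta_\theta\circ H_{f_0}$ sends $\Gamma$ into the algebraic curve $(xy-\theta)^k=x^{k+1}$, which is contained in $X$. By Lemma \ref{lem:model} this map is admissible. So is
$$
E_\theta(z,w):=\Sigma_\theta\circ\beta_\theta\circ H_{f_0}(z,\theta w),\qquad\text{where }\ \Sigma_\theta(x,y):=\Big(y,\frac{x-y^k}{\theta}\Big).
$$
With $Z:=z^k-\delta\theta w$ we have
$$
E_\theta(z,w)=\Big(z+\frac\theta Z,\ -\delta w-\frac{(z+\theta/Z)^k-z^k}{\theta}\Big).
$$
This family extends holomorphically to $\theta=0$, with
$$
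E_0(z,w)=\Big(z,-\delta w-\frac kz\Big)=\operatorname{diag}(1,-\delta)\circ\beta_{k/\delta}(z,w).
$$
Every $\beta_\theta$ with $\theta\in\C^*$ is admissible by Lemma \ref{lem:crit}, and hence so is $E_0$. The maps $\Sigma_T$ and $\operatorname{diag}(1,-\delta)$ can be deformed to the identity through automorphisms of $\C^2$, and $(z,Tw)$ can be deformed to the identity through maps $(z,cw)$ with $c\in\C^*$. These deformations preserve admissibility. We can therefore pass from $\beta_T\circ H_{f_0}$ to $E_T$, then to $E_0$, then to $\beta_{k/\delta}$, and finally to $\beta_t$. After reparametrization we have a smooth path $(E^s)_{0\leq s\leq1}$ of admissible maps from $\beta_T\circ F$ to $\beta_t$.

By compactness all $E^s$ are injective on one neighborhood $N\subset X$ of $\Gamma$. For each $s_0$ the set $E^{s_0}(\Gamma)$ has a polynomially convex compact neighborhood $Q\subset E^{s_0}(N)$. For $s$ near $s_0$ and small $\sigma>0$ we have
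$$
E^s\big(A\times\ov D(0,\sigma\rho)\big)\subset Q\subset E^s(N).
$$
By compactness one $\sigma\in(0,1)$ works for all $s$. By Lemma \ref{lem:crit}, each of the maps $E^s(z,\sigma w)$ sends $P$ to a polynomially convex set.

Finally we extend this path at both ends by letting $\sigma$ increase to $1$. If $t$ and $T$ are large, the images of $P$ remain polynomially convex by Lemmas \ref{lem:crit} and \ref{lem:model}. The lemma now follows from Theorem \ref{thm:AL}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, \textup{(4)}$\Rightarrow$\textup{(1)}]
Let $V$ be a Fatou component that is not Runge, and let $K\subset V$ be compact and connected. For large $n$ the set $F^n(K)$ lies in $P_n:=A_n\times\ov D(0,\rho_n)$. By Lemma \ref{lem:annuli} we can apply Lemmas \ref{lem:model} and \ref{lem:key} to $f$ and $P_n$.

Let $S_n\subset P_n$ be the $\mathcal O(X)$-hull of $F^n(K)$. By Lemma \ref{lem:model} the set $\beta_T(F(S_n))$ is polynomially convex for large $T$. So $F(S_n)$ is $X$-convex, and it contains $S_{n+1}$. Conversely, if $u\in\mathcal O(X)$, then $u\circ F$ is holomorphic near $S_n$. By the Oka--Weil theorem in $X$, its maximum modulus on $S_n$ is attained on $F^n(K)$. Hence $F(S_n)\subset S_{n+1}$. We conclude that
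$$
K^*:=F^{-n}(S_n)
$$
does not depend on $n$ for large $n$.

Since $F^n(K^*)\subset P_n$, by \eqref{eq:fast} we have $F^n\to[1:0:0]$ uniformly on $K^*$. If $K\subset\inter K'$ with $K'\subset V$ compact and connected, then $K^*\subset\inter(K')^*$. This is seen by moving $F^n(K)$ with the automorphisms $(z,w)\mapsto(az,w+b)$ of $X$ that are close to the identity. So $K^*$ lies in the Fatou set. It is also connected, being the hull of a connected set, and hence $K^*\subset V$.

It follows that $V$ has an exhaustion by connected compact sets $K_0,K_1,\dots$, with $K_j\subset\inter K_{j+1}$, and that there are integers $n_0<n_1<\cdots$ such that for all $n\geq n_j$ the set $F^n(K_j)$ is $X$-convex and the conclusion of Lemma \ref{lem:annuli} holds for $K_j$. Put
$$e_j:=\beta_{t_j}\circ F^{n_j}.$$
This map is holomorphic and injective near $K_j$. If the numbers $t_j>0$ are large enough, then for all $j\geq1$:
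\begin{enumerate}
\item[(i)] $e_j(K_{j-1})$ is polynomially convex;
\item[(ii)] $e_j$ is a uniform limit on $K_j$ of maps $\Psi\circ e_{j+1}$ with $\Psi\in\Aut(\C^2)$.
\end{enumerate}
Here (i) follows from Lemma \ref{lem:crit}, and (ii) follows by applying Lemma \ref{lem:key} successively at the times $n_j\leq n<n_{j+1}$. Each $t_j$ is subject to only finitely many lower bounds.

We now choose maps $E_j=\Psi_j\circ e_j$ with $\Psi_j\in\Aut(\C^2)$ recursively, starting with $\Psi_1=\id$. Given $E_j$, by (i) there is a polynomially convex compact neighborhood $Q_j$ of $E_j(K_{j-1})$ with $Q_j\subset E_j(\inter K_j)$. Choose $\epsilon_j>0$, with $\epsilon_j\leq\epsilon_{j-1}/2$ if $j>1$, so small that every holomorphic $E\colon V\to\C^2$ with $\|E-E_j\|\leq2\epsilon_j$ on $K_j$ is injective on $K_{j-1}$ and satisfies
$$
E(K_{j-1})\subset Q_j\subset E(K_j).
$$
By (ii) we can choose $\Psi_{j+1}$ such that $\|E_{j+1}-E_j\|<\epsilon_j$ on $K_j$.

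The maps $E_j$ converge to an injective holomorphic map $E\colon V\to\C^2$. For every $j$ the polynomial hull of $E(K_{j-1})$ lies in $Q_j\subset E(V)$. Thus $E(V)$ is a Runge domain, which completes the proof of Theorem \ref{thm:main}.
\end{proof}

\section{Appendix: A Fatou component that is not Runge}

We show that the exceptional case of Theorem \ref{thm:runge} occurs for every $\delta\neq0$, by adapting Baker's example \cite{Ba1}. Define $b_1:=10$ and $b_{n+1}:=\phi(b_n)$, where
$$
\phi(t):=2t+\sum_{k\geq1}\max\{0,t-b_k\}.
$$
Only the terms with $k<n$ contribute to $\phi(b_n)$, so this is a valid recursion. We have $b_{n+1}\geq2b_n$, and $\phi$ maps $[b_n,b_{n+1}]$ affinely onto $[b_{n+1},b_{n+2}]$ with slope $n+2\geq3$. Let
$$
f(z):=z^2\prod_{k\geq1}\big(1+e^{-b_k}z\big),\qquad F:=H_f .
$$
If $t=\log|z|$ lies in $[b_n+2,b_{n+1}-2]$, then
$$
\big|\log|f(z)|-\phi(t)\big|\leq2\sum_{k\geq1}e^{-|t-b_k|}<1,
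$$
and hence $b_{n+1}+5\leq\log|f(z)|\leq b_{n+2}-5$. For large $n$ the sets
$$
P_n:=\{b_n+2\leq\log|z|\leq b_{n+1}-2,\ |w|\leq e^{b_n}\}
$$
therefore satisfy $F(P_n)\subset P_{n+1}$. Since $\phi(t)\geq2t$, the iterates of $F$ converge to $[1:0:0]$ uniformly on $P_n$. So the interior of $P_n$ lies in a Fatou component $V$, and $V$ does not contain the fixed point $(0,0)$. But $V$ contains a circle $\{|z|=r\}\times\{0\}$, whose polynomial hull contains $(0,0)$. Thus $V$ is not Runge.

\end{document}
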